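\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\Nb}{{\mathbb N}}
\newcommand{\Cb}{{\mathbb C}}
\newcommand{\Eb}{{\mathbb E}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\hind}{h_{\rm ind}}

\allowdisplaybreaks

\begin{document}

\title{Independence and the variational principle in $C^*$-dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

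\begin{abstract}
We prove a variational principle for every automorphism of a separable unital
$C^*$-algebra. The supremum of the Sauvageot--Thouvenot entropies of the invariant
states, which in the nuclear case are their Connes--Narnhofer--Thirring entropies,
equals a measure of independence defined from norms alone. The same holds for pressure.
We then show that this number depends only on the similarity class of the automorphism
as a Banach space operator. Both results rest on a Shannon--McMillan theorem with
noncommutative side information which requires no form of asymptotic Abelianness.
\end{abstract}

\maketitle

\section{Introduction}

The entropy of a homeomorphism of a compact space can be found either by counting
orbits or by maximizing over invariant measures, and the variational principle says
that the answers agree. Whether it is positive can also be decided in a third way.
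By work of Glasner and Weiss \cite{GW}, Huang and Ye \cite{HY}, and Kerr and Li
\cite{DEBS,KL}, positive entropy means that some pair of disjoint closed sets is
independent along a set of times of positive density, or equivalently that the orbit of
some continuous function contains an $\ell_1$-basis along such a set. Conditions of this
kind can be stated without reference to points, and one of the programmes begun in
\cite{KL} is to use them as a foundation for the study of $C^*$-dynamical systems.
Our purpose here is to show that independence determines the exact value of the
entropy, and that it does so in every $C^*$-dynamical system.

For an automorphism $\alpha$ of a $C^*$-algebra $A$, the entropy $h_\varphi(\alpha)$ of an
invariant state $\varphi$ was introduced by Connes and St{\o}rmer \cite{CS} in the tracial
case and by Connes, Narnhofer, and Thirring \cite{CNT} in general. We use the formulation
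of Sauvageot and Thouvenot \cite{ST}, which agrees with CNT entropy when $A$ is nuclear.
The standard noncommutative topological entropy is that of Voiculescu \cite{Voi} and
Brown \cite{Br}. The problem of a noncommutative variational principle (see for instance
Section~8 of \cite{PWY}) has been solved for particular classes: spin chains \cite{Mor},
systems which are asymptotically Abelian with locality \cite{NS1}, and algebras of
Cuntz--Krieger type \cite{PWY,KP}. A principle of a different kind, involving
quasidiagonal approximation of finitely many traces, appears in \cite{JN}. For
Voiculescu--Brown entropy a general principle is impossible, as there are binary shifts for
which this entropy is positive while the only invariant state has entropy zero
\cite{NST,NS3}. The question which remains is what topological quantity the supremum of the
entropies $h_\varphi(\alpha)$ does compute.

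To state the answer, let $a$ be a random element of $A$ which takes finitely many values,
all of them positive contractions. Given independent copies $a_0,a_1,\dots$ of $a$, put
\[ d(a)=\lim_{n\to\infty}\frac1n\,\Eb\,\big\|a_0+\alpha(a_1)+\cdots+\alpha^{n-1}(a_{n-1})\big\| . \]
This is the largest proportion of a random list of demands that a single state can
meet. We prove in Theorem~\ref{T-VP} that, for every separable unital $A$,
\begin{equation}\label{E-main}
\sup_\varphi h_\varphi(\alpha)
=\lim_{t\to\infty}\ \sup\big\{\,t\,d(a):\|\Eb a\|\le e^{-t}\big\},
\end{equation}
together with the corresponding formula for pressure. If $a$ is drawn uniformly from a
partition of unity with $k$ elements then we can take $t=\log k$, and $d(a)$ is an averaged
form of the independence density of \cite{KL}. The right side of \eqref{E-main} thus has the
form of an independence density times $\log k$. It involves no states, no entropy
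functions, and no finite-dimensional approximation, and no hypothesis of nuclearity,
exactness, or approximate commutativity is made.

Our second result concerns Banach space geometry. It was shown in \cite{DEBS} that the
vanishing of contractive approximation (CA) entropy, and in particular of topological
entropy, is preserved by equivariant linear isomorphisms. It was also shown there that the
value of CA entropy is not preserved, and that it is infinite for the shift on
$M_k^{\otimes\Zb}$ for all $k\ge2$. We prove in Theorem~\ref{T-linear} that the number
\eqref{E-main} is preserved exactly by equivariant linear isomorphisms of arbitrary
distortion. More generally, it cannot increase on passing to equivariant linear
subquotients. So the topological entropy of a homeomorphism of $X$ is determined by the
similarity class of its composition operator on $C(X)$, although by Milutin's theorem
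\cite{Mil} the Banach space $C(X)$ is the same for all uncountable compact metrizable $X$.
Likewise the shifts on the algebras $M_k^{\otimes\Zb}$ are pairwise nonsimilar.

Both theorems come from a Shannon--McMillan theorem for a classical process which is coupled
to a $C^*$-dynamical system (Theorem~\ref{T-SM}). Earlier results in this direction treat
independent copies of a source with quantum side information \cite{DW}, independent or
sequentially generated states on von Neumann algebras \cite{FGR}, quantum lattice systems
and channels into them \cite{BKSS,BB}, and asymptotically Abelian systems with locality
\cite{NS2}. In those settings there is a tensor product structure which allows measurements at
different times to be combined. We have no such structure, and a measurement at
one time may destroy the information that is available at all other times. What replaces
it is an estimate for products of functions of noncommuting sums (Lemma~\ref{L-key}), in
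which only the independence of the classical coordinates is used.

Section~\ref{S-prelim} fixes notation and defines the invariants. In Section~\ref{S-tests}
we express conditional entropy through the success probabilities of tests, and in
Section~\ref{S-calculus} we prove the key estimate. These are combined in
Section~\ref{S-SM} to obtain the Shannon--McMillan theorem. Section~\ref{S-VP} establishes
the variational principle. Along the way we find that the entropy of an extreme invariant
state can be computed from couplings with Bernoulli shifts alone, which may be regarded as a
noncommutative form of Sinai's theorem. Section~\ref{S-linear} is devoted to linear
invariance.

\section{Notation and basic notions}\label{S-prelim}

A {\it system} is a pair $(A,\alpha)$ where $A$ is a separable unital $C^*$-algebra and
$\alpha$ is a $^*$-automorphism of $A$. A {\it test} is an element $a$ of a unital
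$C^*$-algebra with $0\le a\le1$. For a self-adjoint element $b$ we write $\tp(b)$ for the
largest point of its spectrum, which is the largest value of a state at $b$. When a state has
been fixed we let the algebra act on its GNS space, and write $\Omega$ for the cyclic vector.

The relative entropy of a state $\omega$ with respect to a positive functional $\psi$ on a
unital $C^*$-algebra $D$ is given by Kosaki's formula \cite{Kos}
\begin{equation}\label{E-Kosaki}
\begin{gathered}
S(\omega,\psi)=\sup_{c>0}\Big(c-\int_{-c}^\infty g(t)\,dt\Big),\\
g(t)=\inf_{y\in D}\big(\omega((1-y)^*(1-y))+e^{-t}\psi(yy^*)\big).
\end{gathered}
\end{equation}
For density matrices this is the trace of $\omega(\log\omega-\log\psi)$. We use three standard
facts, for which see Chapter~5 of \cite{OP}. The function $S$ is a supremum of weak$^*$
continuous affine functions of the pair $(\omega,\psi)$. It does not increase when both
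arguments are composed with a unital completely positive map. Finally, if $E$ is a conditional
expectation onto a subalgebra $D'$ and $\psi\circ E=\psi$ then
$S(\omega,\psi)=S(\omega|_{D'},\psi|_{D'})+S(\omega,\omega\circ E)$.

Let $(A,\alpha)$ be a system and $K$ a nonempty finite set. Put $\kappa=\log|K|$, let $\sigma$
be the shift $(\sigma x)_j=x_{j+1}$ on $K^\Zb$, and define an automorphism $\gamma$ of
$D=C(K^\Zb,A)$ by
\[ \gamma(F)(x)=\alpha(F(\sigma x)). \]
For a finite set $I\subseteq\Zb$ we denote by $D_I$ the algebra of all $F\in D$ which depend only
on the coordinates in $I$, and we abbreviate $D_{[0,n)}$ to $D_n$. An element of $D_n$ is a
family $F=(F_w)_{w\in K^n}$ in $A$, and we set
\[ \Tr F=\sum_{w\in K^n}F_w\in A . \]
For $\psi\in D^*$ and $w\in K^n$ we define $\psi_w\in A^*$ by $\psi_w(a)=\psi(1_{[w]}a)$, where
$[w]$ is the cylinder set of $w$. Thus $\psi(F)=\sum_w\psi_w(F_w)$ for $F\in D_n$.

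A {\it coupling} is a $\gamma$-invariant state $\lambda$ on $D$ for some $K$. Its {\it marginals}
are its restrictions to $A$ and to $C(K^\Zb)$. These are an $\alpha$-invariant state $\varphi$
and a $\sigma$-invariant probability measure $\mu$, and we write $h(\mu)$ for the
Kolmogorov--Sinai entropy of the latter. We call $\lambda$ {\it ergodic} if it is an extreme point
of the set of couplings. In this case $\mu$ is ergodic, since an invariant set of measure strictly
between $0$ and $1$ would decompose $\lambda$. The conditional entropy of $n$ symbols given $A$ is
\[ H_n(\lambda)=-S(\lambda|_{D_n},\varphi\circ\Tr)
=-\sum_{w\in K^n}\mu[w]\log\mu[w]-S(\lambda|_{D_n},(\varphi\otimes\mu)|_{D_n}). \]
It lies in $[0,n\kappa]$. It is also subadditive. Indeed, if $\Tr':D_{m+n}\to D_m$ denotes summation
over the last $n$ coordinates then
\[ H_{m+n}(\lambda)=H_m(\lambda)-S(\lambda|_{D_{m+n}},\lambda\circ\Tr'), \]
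and on restricting to $D_{[m,m+n)}$ we see that the last relative entropy is at least
$-H_n(\lambda)$. We can therefore set
\[ s(\lambda)=\lim_{n\to\infty}\frac{H_n(\lambda)}n=\inf_n\frac{H_n(\lambda)}n,
\qquad I(\lambda)=h(\mu)-s(\lambda). \]

\begin{definition}[\cite{ST}]
The {\it entropy} $h_\varphi(\alpha)$ of an $\alpha$-invariant state $\varphi$ is the supremum of
$h(\mu)-H_1(\lambda)$ over all finite sets $K$ and all couplings $\lambda$ whose marginal on $A$
is $\varphi$.
\end{definition}

When $A$ is nuclear this is the CNT entropy, and in particular for commutative $A$ it is the
Kolmogorov--Sinai entropy (see \cite{ST} or Section~5.1 of \cite{NS3}).

By Choquet's theorem every coupling is the barycentre of a probability measure on the ergodic
couplings, to which we refer as its {\it components}. If one of the marginals is extreme among the
invariant states or measures, then almost every component has that same marginal.

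\begin{lemma}\label{L-comp}
Let $\lambda$ be a coupling with marginals $\varphi$ and $\mu$, and let $f\in A$ be self-adjoint.
Then there is an ergodic coupling $\lambda'$ with
$I(\lambda')+\lambda'(f)\ge h(\mu)-H_1(\lambda)+\varphi(f)$. If $\varphi$ is an extreme invariant state
then we may take $\lambda'|_A=\varphi$.
\end{lemma}

\begin{proof}
The function $\lambda\mapsto h(\mu)$ is affine and upper semicontinuous, so that its value at
$\lambda$ is its mean over the components. The function $H_1$ is an infimum of continuous affine
functions, and so $H_1(\lambda)$ is at least its mean over the components. Since $s\le H_1$, a set of
components of positive measure satisfies the inequality.
\end{proof}

We now define the topological invariants.

\begin{definition}\label{D-random}
A {\it random test} is a function $a$ from a finite probability space $(K,Q)$ to the tests in $A$.
Let $a_0,a_1,\dots$ be independent copies of $a$. For a self-adjoint $f\in A$ and $t>0$ we set
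\begin{align*}
p_t(f,a)&=\lim_{n\to\infty}\frac1n\,\Eb\,\tp\bigg(\sum_{j=0}^{n-1}\alpha^j(f+ta_j)\bigg),\\
P_t(\alpha,f)&=\sup\big\{p_t(f,a):a\text{ is a random test with }\|\Eb a\|\le e^{-t}\big\},
\end{align*}
the first limit existing by subadditivity. The {\it independence pressure} of $f$ is
$P(\alpha,f)=\lim_{t\to\infty}P_t(\alpha,f)$, and we write $\hind(\alpha)$ for $P(\alpha,0)$.
\end{definition}

The existence of the limit in $(-\infty,\infty]$ is part of Theorem~\ref{T-VP}. Since
$p_t(0,a)=t\,d(a)$, the number $\hind(\alpha)$ is the right side of \eqref{E-main}.

\begin{example}
Let $T$ be a homeomorphism of a compact metrizable space $X$ and let $U_1,\dots,U_k$ be disjoint
closed subsets of $X$. Take tests in $C(X)$ with disjoint supports, the $i$th of which equals $1$ on
$U_i$, and let $a$ be drawn uniformly from them. Then $\|\Eb a\|\le1/k$. If $J$ is an independence set
for $(U_1,\dots,U_k)$ in the sense of \cite{KL}, then for every outcome we have
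$\|\sum_{j<n}a_j\circ T^j\|\ge|J\cap[0,n)|$. Hence $d(a)$ is at least the independence density of
$(U_1,\dots,U_k)$.
\end{example}

\section{Conditional entropy and tests}\label{S-tests}

Let $\lambda$ be a coupling with marginals $\varphi$ and $\mu$. For $n\in\Nb$ and real $t$ we define
\[ \theta_n(t)=\sup\big\{\lambda(T):T\text{ is a test in }D_n\text{ with }\|\Tr T\|\le e^t\big\}. \]
When $A$ is commutative this is essentially the probability that, having observed $A$, we can place
the first $n$ symbols on a list of length $e^t$. The function $\theta_n$ is nondecreasing and equals $1$
for $t\ge n\kappa$.

The following proposition is in the spirit of the known links between relative entropy and hypothesis
testing \cite{HP,Fre}. We derive it from \eqref{E-Kosaki}.

\begin{proposition}\label{P-layer}
There is a constant $C$ depending only on $|K|$ such that for all $n\ge2$ we have
\[ \bigg|H_n(\lambda)-\int_0^\infty(1-\theta_n(t))\,dt\bigg|\le C\log n . \]
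\end{proposition}

\begin{proof}
Let $g$ be as in \eqref{E-Kosaki} for $\omega=\lambda|_{D_n}$ and $\psi=\varphi\circ\Tr$. Taking $y=0$
and $y=1$ shows that $g(t)\le\min(1,e^{n\kappa-t})$. Since $\lambda_w\le\varphi$ for each $w$, we have
$\psi(yy^*)\ge\lambda(yy^*)\ge|\lambda(y)|^2$, and so
\[ g(t)\ge\inf_{c\ge0}(1-2c+e^{-t}c^2)=1-e^t . \]
By \eqref{E-Kosaki} we have $H_n(\lambda)=\int_0^\infty g-\int_{-\infty}^0(1-g)$, which therefore
differs from $\int_0^\infty g$ by at most $1$. It remains to compare $g$ with $1-\theta_n$.

If $T$ is a test with $\|\Tr T\|\le e^t$ then on taking $y=T$ we get $g(t+\log n)\le1-\lambda(T)+1/n$.
Integrating over $[0,n\kappa]$ and using $g(t)\le e^{n\kappa-t}$ for the tail, we obtain
\[ \int_0^\infty g\le\int_0^\infty(1-\theta_n)+\log n+\kappa+1 . \]

For the other direction put $\eta=1/n$, fix $t$, and choose a $y\in D_n$ with
\[ \|(1-y)\Omega\|^2+e^{-t}\psi(yy^*)\le g(t)+\eta^2 . \]
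Set $R=yy^*(yy^*+\eta^2)^{-1}$. Then $\|(1-R)^{1/2}y\|\le\eta$, so that
\[ \lambda(1-R)^{1/2}=\|(1-R)^{1/2}\Omega\|\le\|(1-y)\Omega\|+\eta\le g(t)^{1/2}+2\eta , \]
and hence $\lambda(1-R)\le g(t)+8\eta$. Also
$\varphi(\Tr R)\le\eta^{-2}\psi(yy^*)\le2\eta^{-2}e^t$. Put $\Lambda=2\eta^{-4}e^t$ and
$b=(1+\Lambda^{-1}\Tr R)^{-1/2}\in A$. The test $T=bRb$ satisfies $\Tr T=b(\Tr R)b\le\Lambda$. Since
\[ \|(1-b)\Omega\|^2\le\varphi(1-b^2)\le\Lambda^{-1}\varphi(\Tr R)\le\eta^2 , \]
we have $\lambda(T)\ge\lambda(R)-2\eta$. Thus $1-\theta_n(t+\log(2n^4))\le g(t)+10/n$, and integrating over
$[0,n\kappa]$ gives
\[ \int_0^\infty(1-\theta_n)\le\int_0^\infty g+\log(2n^4)+10\kappa . \qedhere \]
\end{proof}

\section{Independence and functional calculus}\label{S-calculus}

Let $\nu$ be the uniform Bernoulli measure on $K^\Zb$. The formula
\[ \|F\|_\nu=\Big\|\int F(x)F(x)^*\,d\nu(x)\Big\|^{1/2} \]
defines a Hilbert $A$-module norm on $D$. It is $\gamma$-invariant and is dominated by the $C^*$-norm, and for
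$F\in D_n$ we have $\|\Tr FF^*\|=e^{n\kappa}\|F\|_\nu^2$.

Our aim in this section is a large deviation bound for the event that, at each of several levels, a given
proportion of a list of unlikely tests succeeds. As the tests do not commute, such an event has to be
represented by a product of cutoff functions, and the choice of cutoff matters. We use the classical
device of repeated convolution (see Section~1.3 of \cite{Hor}).

Fix $N\ge2$ and $0<\delta\le1/3$. Let $\chi$ be the convolution of $1_{[0,2N]}$ with $N+2$ copies of
$\delta^{-1}1_{[0,\delta]}$. This function is continuous, takes values in $[0,1]$, vanishes on $(-\infty,0]$,
and equals $1$ on $[2\delta N,2N]$. We have $\chi(u)=\int\hat\chi(t)e^{itu}\,dt$ where
$|\hat\chi(t)|\le\frac N\pi\min(1,2/(\delta|t|))^{N+2}$, and consequently
\begin{equation}\label{E-cutoff}
\int|t|^r|\hat\chi(t)|\,dt\le2N(2/\delta)^{N+1}\qquad(0\le r\le N).
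\end{equation}

\begin{lemma}\label{L-key}
Let $I_0,I_1,\dots,I_N$ be pairwise disjoint finite subsets of $\Zb$, and write $E_j$ for the operation of
averaging uniformly over the coordinates in $I_j$. Let $L\in\Nb$, let $0<\tau\le1$, and let $c_1,\dots,c_L$ be
real numbers. Suppose that for $1\le l\le L$ and $1\le j\le N$ we are given a test
$T_{l,j}\in D_{I_0\cup I_j}$ with $E_j(T_{l,j})\le\tau^{L+1-l}$. Put $S_l=\sum_{j=1}^NT_{l,j}$ and
\[ Y=\chi(S_1-c_1N)\,\chi(S_2-c_2N)\cdots\chi(S_L-c_LN). \]
Then $\|Y\|_\nu^2\le(4/\delta)^{4LN}\,\tau^{N(c_1+\cdots+c_L)}$.
\end{lemma}

\begin{proof}
We first expand a single factor, dropping the index $l$. For $J\subseteq\{1,\dots,N\}$ put
$S_J=\sum_{j\in J}T_j$. For $J\subseteq J'$, Duhamel's formula reads
\[ e^{itS_{J'}}=e^{itS_J}+i\sum_{j\in J'\setminus J}\int_0^te^{iuS_J}\,T_j\,e^{i(t-u)S_{J'}}\,du . \]
Start with $J=\emptyset$, and repeatedly apply the formula to the last exponential, each time adding the new
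index $j$ to $J$. This yields $e^{itS_{J'}}=\sum_{J\subseteq J'}V_J(t)$, where $V_\emptyset(t)=1$ and, for
$|J|=r\ge1$,
\[ V_J(t)=(it)^r\sum_{(j_1,\dots,j_r)}\int
T_{j_1}e^{itu_1S_{J(1)}}\,T_{j_2}e^{itu_2S_{J(2)}}\cdots T_{j_r}e^{itu_rS_{J(r)}}\,du . \]
Here the sum is over the $r!$ orderings of $J$, we write $J(q)=\{j_1,\dots,j_q\}$, and the integral is over the
simplex $\{u\in[0,1]^r:u_1+\cdots+u_r\le1\}$, which has volume $1/r!$. Note that $V_J(t)$ does not depend on
$J'$. Setting $W_J=\int\hat\chi(t)e^{-itcN}V_J(t)\,dt$, we get
\[ \chi(S_{J'}-cN)=\sum_{J\subseteq J'}W_J . \]
If $|J'|\le cN$ then $S_{J'}\le cN$ and the left side vanishes. It follows by induction on $|J|$ that $W_J=0$
whenever $|J|\le cN$.

Call a product $T_{j_1}U_1T_{j_2}U_2\cdots T_{j_r}U_r$ a {\it word on $J$} if $j_1,\dots,j_r$ is an ordering of
$J$ and each $U_q$ is a unitary depending only on the coordinates in $I_0\cup I_{j_1}\cup\cdots\cup I_{j_q}$.
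We have shown that $\chi(S-cN)$ is an integral of words on sets $J$ with $|J|>cN$. By \eqref{E-cutoff}, the
complex measure against which we integrate has total variation at most
\[ 2^N\cdot2N(2/\delta)^{N+1}=N(4/\delta)^{N+1}\le(4/\delta)^{2N}. \]
Therefore $Y$ is an integral, against a measure of total variation at most $(4/\delta)^{2LN}$, of products
$Z=Z_1\cdots Z_L$ in which $Z_l$ is a word in the tests $T_{l,j}$ on a set $J_l$ with $|J_l|>c_lN$. It suffices
to show that $\|Z\|_\nu^2\le\tau^{N(c_1+\cdots+c_L)}$ for each such product.

Read the individual factors of $Z$ from left to right. For $j\in J_1\cup\cdots\cup J_L$ let $l(j)$ be the least
$l$ with $j\in J_l$, and say that the factor $T_{l(j),j}$ {\it opens} $j$. No factor to its left depends on the
coordinates in $I_j$. Now remove the factors one at a time from the right. If the last factor $G$ of a product
$FG$ opens $j$, then $F$ does not depend on the coordinates in $I_j$, and so
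\[ \int FG^2F^*\,d\nu=\int F\,E_j(G^2)\,F^*\,d\nu\le\tau^{L+1-l(j)}\int FF^*\,d\nu . \]
For any other factor $G$ we simply use $FGG^*F^*\le FF^*$. Thus $\|Z\|_\nu^2\le\tau^M$, where
\[ M=\sum_j(L+1-l(j))=\sum_{l=1}^L|J_1\cup\cdots\cup J_l|\ge N\sum_{l=1}^Lc_l . \qedhere \]
\end{proof}

\section{A Shannon--McMillan theorem for couplings}\label{S-SM}

To apply Lemma~\ref{L-key} we need a law of large numbers. In an extreme invariant state of a noncommutative
algebra, ergodic averages need not concentrate, as one sees from the identity automorphism of $M_2$ and a pure
state. The next lemma shows that they do concentrate after compression by a single local element. The term
$\lfloor\sqrt j\rfloor$ is there because $\lambda$ need not be ergodic for $\gamma^m$.

\begin{lemma}\label{L-LLN}
Let $\lambda$ be an ergodic coupling, let $T_1,\dots,T_L$ be tests in $D$, let $m\in\Nb$, and let $\eta>0$. Then
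there are an $M\in\Nb$ and a test $b\in D_{[-M,M)}$ such that, with $n_j=M+m(j-1)+\lfloor\sqrt j\rfloor$,
\[ \limsup_{N\to\infty}\bigg\|\frac1N\sum_{j=1}^Nb\,\gamma^{n_j}(T_l)\,b\,\Omega-\lambda(T_l)\Omega\bigg\|<\eta
\qquad(1\le l\le L). \]
\end{lemma}

\begin{proof}
Let $U$ be the unitary on the GNS space given by $UF\Omega=\gamma(F)\Omega$, and let $\Pi$ be the projection onto
its fixed vectors. Whatever the value of $M$, we have $\frac1N\sum_{j=1}^Nz^{n_j}\to0$ for every $z\ne1$ on the
unit circle. Indeed if $z^m\ne1$ then the sum over each of the at most $\sqrt N$ intervals on which
$\lfloor\sqrt j\rfloor$ is constant is bounded by $2/|1-z^m|$. If $z^m=1$ then, up to a unimodular factor, the sum
is $\sum_{1\le q<\sqrt N}(2q+1)z^q+O(\sqrt N)=O(\sqrt N)$. By the spectral theorem,
\[ \frac1N\sum_{j=1}^N\gamma^{n_j}(T_l)\Omega\to\Pi T_l\Omega . \]

Let $e\in D''$ be the projection onto the closure of $D'\Omega$. Since $\lambda$ is extreme, the only operators
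which commute with both $D$ and $U$ are the scalars \cite[Theorem 4.3.17]{BR}. Given $y\in D'$, any weak cluster
point of the Ces\`aro means of the operators $U^jyU^{-j}$ is therefore a scalar, and so $\Pi y\Omega\in\Cb\Omega$.
It follows that $\Pi e$ is the projection onto $\Cb\Omega$, and hence so is its adjoint $e\Pi$. In particular
$e\Omega=\Omega$ and $e\Pi T_l\Omega=\lambda(T_l)\Omega$.

By the Kaplansky density theorem we can find an $M$ and a test $b\in D_{[-M,M)}$ such that
$\|b\Omega-\Omega\|<\eta/2$ and $\|b\Pi T_l\Omega-\lambda(T_l)\Omega\|<\eta/2$ for all $l$. The triangle inequality
now gives the lemma.
\end{proof}

For $A=\Cb$ the following is the classical Shannon--McMillan theorem, stated in terms of the number of words needed
to cover a set of large measure.

\begin{theorem}\label{T-SM}
Let $\lambda$ be an ergodic coupling. Then
\[ \lim_{n\to\infty}\theta_n(rn)=
\begin{cases}1&\text{if }r>s(\lambda),\\0&\text{if }r<s(\lambda).\end{cases} \]
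\end{theorem}

\begin{proof}
Suppose that $r>s(\lambda)$, and let $C$ be as in Proposition~\ref{P-layer}. Choose $L\in\Nb$ and $0<\delta\le1/3$,
and then $m\ge2$, so that
\begin{equation}\label{E-choice}
\frac\kappa L+4\delta\kappa+\frac{H_m(\lambda)+C\log m+4L\log(4/\delta)}m<r .
\end{equation}
Put $\Delta=m\kappa/L$ and $\tau=e^{-\Delta}$. For $1\le l\le L$ take a test $T_l\in D_m$ with
\[ \|\Tr T_l\|\le e^{(l-1)\Delta},\qquad\lambda(T_l)\ge\theta_m((l-1)\Delta)-\delta , \]
and set $c_l=\lambda(T_l)-3\delta$. Note that $\int T_l\,d\nu=e^{-m\kappa}\Tr T_l\le\tau^{L+1-l}$. Since $\theta_m$ is
nondecreasing, Proposition~\ref{P-layer} gives
\[ \Delta\sum_{l=1}^L\big(1-\theta_m((l-1)\Delta)\big)\le\Delta+H_m(\lambda)+C\log m , \]
and hence
\begin{equation}\label{E-levels}
\Delta\sum_{l=1}^Lc_l\ge m\kappa-\Delta-H_m(\lambda)-C\log m-4\delta m\kappa .
\end{equation}

Let $0<\eta<\delta/L$, and take $M$, $b$, and $n_j$ as in Lemma~\ref{L-LLN}. The intervals $I_0=[-M,M)$ and
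$I_j=[n_j,n_j+m)$ for $j\ge1$ are pairwise disjoint. The tests $T_{l,j}=b\,\gamma^{n_j}(T_l)\,b$ belong to
$D_{I_0\cup I_j}$ and satisfy $E_j(T_{l,j})\le\tau^{L+1-l}$. Given a large $n$, let $N$ be the largest integer with
$2M+mN+\sqrt N\le n$, so that $n/N\to m$. Form $S_l$ and $Y$ as in Lemma~\ref{L-key}. Then $T=\gamma^M(YY^*)$ is a test
in $D_n$, and
\[ \|\Tr T\|=e^{n\kappa}\|Y\|_\nu^2\le e^{n\kappa}(4/\delta)^{4LN}e^{-N\Delta(c_1+\cdots+c_L)} . \]
By \eqref{E-choice} and \eqref{E-levels}, this is at most $e^{rn}$ when $n$ is large.

We next estimate $\lambda(T)$. For $u\in[0,N]$ we have
\[ |1-\chi(u-c_lN)|\le\delta^{-1}|u/N-\lambda(T_l)| . \]
Indeed if $u/N\ge\lambda(T_l)-\delta$ then $u-c_lN\in[2\delta N,2N]$ and the left side is zero, while otherwise the right
side exceeds $1$. Lemma~\ref{L-LLN} thus gives $\|\chi(S_l-c_lN)\Omega-\Omega\|\le\eta/\delta$ for all $l$ when $n$ is large.
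The factors of $Y$ are contractions, so that $\|Y\Omega-\Omega\|\le L\eta/\delta$ and
\[ \lambda(T)=\lambda(YY^*)\ge|\lambda(Y)|^2\ge(1-L\eta/\delta)^2 . \]
As $\eta$ can be taken arbitrarily small, $\theta_n(rn)\to1$.

Now suppose that $r<s(\lambda)$. If $r<0$ then $\theta_n(rn)\le e^{rn}\to0$, because $\lambda(T)\le\varphi(\Tr T)$ for every
test $T$. Assume then that $r\ge0$, and that $\theta_n(rn)\ge c$ for some $c>0$ and infinitely many $n$. For every
$r'>s(\lambda)$ and these $n$, Proposition~\ref{P-layer} and the first part of the proof give
\[ \frac{H_n(\lambda)}n\le r+(1-c)(r'-r)+\kappa\big(1-\theta_n(r'n)\big)+o(1)=r+(1-c)(r'-r)+o(1). \]
Letting $n\to\infty$ and then $r'\to s(\lambda)$ we get $s(\lambda)\le s(\lambda)-c(s(\lambda)-r)$, a contradiction.
\end{proof}

\section{Bernoulli couplings and the variational principle}\label{S-VP}

A random test $a$ on $(K,Q)$ determines a test $T_a\in D_1$ by $T_a(x)=a(x_0)$. By a {\it Bernoulli coupling} for $a$ we
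mean a coupling whose marginal on $K^\Zb$ is $Q^\Zb$. We begin with the easier half of the variational principle.

\begin{lemma}\label{L-easy}
Let $a$ be a random test, let $f\in A$ be self-adjoint, and let $t>1$.
\begin{enumerate}
\item The number $p_t(f,a)$ is the maximum of $\lambda(f)+t\lambda(T_a)$ over all Bernoulli couplings $\lambda$ for $a$.
\item If $\|\Eb a\|\le e^{-t}$ and $\lambda$ is a Bernoulli coupling for $a$ with $\lambda|_A=\varphi$, then
\[ h_\varphi(\alpha)\ge S(\lambda|_{D_1},\varphi\otimes Q)\ge(t-\sqrt t)\,\lambda(T_a)-e^{-\sqrt t}. \]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $\mu=Q^\Zb$ and $F^{(n)}=\sum_{j<n}\gamma^j(f+tT_a)\in D_n$. Then $p_t(f,a)$ is the limit of
$\frac1n\sum_w\mu[w]\tp(F^{(n)}_w)$. For a Bernoulli coupling $\lambda$ we have
\[ n\lambda(f+tT_a)=\sum_w\lambda_w(F^{(n)}_w)\le\sum_w\mu[w]\tp(F^{(n)}_w), \]
which gives one inequality. For the other, choose states $\rho_w$ on $A$ with $\rho_w(F^{(n)}_w)=\tp(F^{(n)}_w)$ and define
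a state on $D$ by $\Lambda_n(G)=\sum_w\int_{[w]}\rho_w(G(x))\,d\mu(x)$. Any weak$^*$ cluster point $\lambda$ of the states
$\frac1n\sum_{j<n}\Lambda_n\circ\gamma^j$ is a Bernoulli coupling with $\lambda(f+tT_a)=p_t(f,a)$.

(2) As $h(\mu)$ is the Shannon entropy of $Q$, we have $h(\mu)-H_1(\lambda)=S(\lambda|_{D_1},\varphi\otimes Q)$, which gives the
first inequality. Put $\theta=\lambda(T_a)$ and $q=\varphi(\Eb a)\le e^{-t}$. By monotonicity, this relative entropy is at least
that of $(\theta,1-\theta)$ with respect to $(q,1-q)$. By the Gibbs variational inequality the latter is at least
$v\theta-\log(1-q+qe^v)\ge v\theta-qe^v$ for every $v\ge0$. Take $v=t-\sqrt t$.
\end{proof}

In the other direction we must replace an arbitrary ergodic process by an independent one. We do this by covering its blocks
with independent random sets, a version of the soft covering argument of information theory \cite{HV}.

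\begin{lemma}\label{L-cover}
Let $\mu$ be an ergodic measure on $K^\Zb$, let $0<u<h(\mu)$, and let $\varepsilon>0$. The following holds for all sufficiently
large $m$. Let $\cC$ be the collection of all subsets of $K^m$, and let $Q$ be the law on $\cC$ under which each word is included
independently with probability $q=e^{-um}$. Then there are, on a common probability space, a point $x$ with law $\mu$ and
independent sets $C_0,C_1,\dots$ with law $Q$ such that for each $j$ the word $w_j=x_{[jm,(j+1)m)}$ belongs to $C_j$ with
probability at least $1-2\varepsilon$.
\end{lemma}

\begin{proof}
Let $p$ be any probability distribution on $K^m$, and put $W_p=\{w:p(w)\le\varepsilon^2q\}$. For $C\in\cC$ set
$\ell(C)=p(C\cap W_p)/q$. With respect to $Q$ the function $\ell$ has mean $p(W_p)$ and variance at most
$\sum_{w\in W_p}p(w)^2/q\le\varepsilon^2$. Define a measure on $K^m\times\cC$ by
\[ \xi(w,C)=\frac{p(w)\,Q(C)\,1_{C\cap W_p}(w)}{q\max(1,\ell(C))} . \]
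Its marginals are bounded above by $p$ and $Q$, and its total mass is $\Eb\min(1,\ell)\ge p(W_p)-\varepsilon$. On adding the
normalized product of the two deficits we obtain a probability measure $\xi_p$, depending measurably on $p$, which has marginals
$p$ and $Q$ and gives the event $w\in C$ probability at least $p(W_p)-\varepsilon$.

Now let $x$ have law $\mu$, and let $p_j$ be the conditional law of $w_j$ given $x_{(-\infty,jm)}$. By the chain rule,
$-\log p_j(w_j)$ is a Birkhoff sum of length $m$ of the information function of $\mu$, whose integral is $h(\mu)$. The ergodic
theorem shows that when $m$ is large we have $w_j\in W_{p_j}$ with probability at least $1-\varepsilon$, that is,
$\Eb\,p_j(W_{p_j})\ge1-\varepsilon$.

Given $x$, choose the sets $C_j$ independently, with $C_j$ distributed according to $\xi_{p_j}$ conditioned on its first coordinate
being $w_j$. The sets $C_0,\dots,C_{j-1}$ are produced from $x_{(-\infty,jm)}$ and auxiliary randomness. So, conditionally on these
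sets and on $x_{(-\infty,jm)}$, the word $w_j$ still has law $p_j$ and the pair $(w_j,C_j)$ has law $\xi_{p_j}$. Hence the sets $C_j$
are independent with law $Q$, and $w_j\in C_j$ with probability at least $1-2\varepsilon$.
\end{proof}

\begin{proposition}\label{P-Bernoulli}
Let $\lambda$ be an ergodic coupling with $\lambda|_A=\varphi$, let $0<r<I(\lambda)$, and let $0<\varepsilon<1/5$. Then for every
sufficiently large $t$ there are a random test $a$ with $\|\Eb a\|\le e^{-t}$ and a Bernoulli coupling $\lambda'$ for $a$ such that
$\lambda'|_A=\varphi$ and $t\lambda'(T_a)\ge(1-5\varepsilon)r$.
\end{proposition}

\begin{proof}
Let $\mu$ be the marginal of $\lambda$ on $K^\Zb$. Choose $u$ with $s(\lambda)+r<u<h(\mu)$, and put $m=\lceil t/r\rceil$. When $t$ is
large, Lemma~\ref{L-cover} applies, and Theorem~\ref{T-SM} provides a test $T\in D_m$ with
\[ \lambda(T)\ge1-\varepsilon,\qquad\|\Tr T\|\le\varepsilon e^{(u-r)m}. \]
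With the notation of Lemma~\ref{L-cover}, define a random test on $(\cC,Q)$ by
\[ a(C)=R_C(R_C+\varepsilon)^{-1},\qquad R_C=\sum_{w\in C}T_w . \]
As $a(C)\le\varepsilon^{-1}R_C$, we have $\Eb a\le\varepsilon^{-1}e^{-um}\Tr T\le e^{-rm}\le e^{-t}$. Since the function
$v\mapsto v/(v+\varepsilon)$ is operator monotone, for $w\in C$ we have
\begin{equation}\label{E-union}
a(C)\ge T_w(T_w+\varepsilon)^{-1}\ge T_w-\varepsilon .
\end{equation}

Take $x$ and $C_0,C_1,\dots$ as in Lemma~\ref{L-cover}. Define a random point $y\in\cC^\Zb$ by setting $y_{jm}=C_j$ for $j\ge0$ and
drawing the remaining coordinates independently from $Q$. Then $y$ has law $Q^\Zb$. Fix $N\in\Nb$ and consider the random state
$\rho=\lambda_v/\mu[v]$ on $A$, where $v=x_{[0,mN)}$. The formula
\[ \Lambda_N(G)=\Eb\,\rho(G(y)) \]
defines a state on $C(\cC^\Zb,A)$ with marginals $\varphi$ and $Q^\Zb$. Write $\gamma$ also for the automorphism of this algebra. For
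$0\le j<N$ we have $\Eb\,\rho(\alpha^{jm}(T_{w_j}))=\lambda(\gamma^{jm}(T))=\lambda(T)$, and so by \eqref{E-union}
\[ \Lambda_N(\gamma^{jm}(T_a))=\Eb\,\rho(\alpha^{jm}(a(C_j)))\ge\lambda(T)-3\varepsilon\ge1-4\varepsilon . \]
Let $\lambda'$ be a weak$^*$ cluster point of the states $\frac1{mN}\sum_{i<mN}\Lambda_N\circ\gamma^i$ as $N\to\infty$. This is a Bernoulli
coupling for $a$ with $\lambda'|_A=\varphi$, and since $T_a\ge0$ it satisfies $\lambda'(T_a)\ge(1-4\varepsilon)/m$. As $t/m\to r$, the
proposition follows.
\end{proof}

\begin{theorem}\label{T-VP}
Let $(A,\alpha)$ be a system and let $f\in A$ be self-adjoint. Then the limit defining $P(\alpha,f)$ exists, and
\[ P(\alpha,f)=\sup_\varphi\big(h_\varphi(\alpha)+\varphi(f)\big), \]
where $\varphi$ ranges over the $\alpha$-invariant states. In particular $\hind(\alpha)=\sup_\varphi h_\varphi(\alpha)$.
\end{theorem}

\begin{proof}
Denote the right side by $V$. Let $\lambda$ be an ergodic coupling. If $I(\lambda)>0$ then Proposition~\ref{P-Bernoulli} and
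Lemma~\ref{L-easy}(1) give
\[ \liminf_{t\to\infty}P_t(\alpha,f)\ge I(\lambda)+\lambda(f). \]
If $I(\lambda)\le0$ then the same inequality follows by taking $a=0$. By Lemma~\ref{L-comp} we conclude that
$\liminf_tP_t(\alpha,f)\ge V$.

For the reverse inequality we may assume that $h=\sup_\varphi h_\varphi(\alpha)$ is finite. Let $t>1$ and let $a$ be a random test with
$\|\Eb a\|\le e^{-t}$. Take a Bernoulli coupling $\lambda$ which attains the maximum in Lemma~\ref{L-easy}(1), and put
$\varphi=\lambda|_A$. By Lemma~\ref{L-easy}(2),
\[ p_t(f,a)\le\varphi(f)+\frac{h_\varphi(\alpha)+e^{-\sqrt t}}{1-t^{-1/2}}\le V+\frac{t^{-1/2}h+e^{-\sqrt t}}{1-t^{-1/2}} . \]
Thus $\limsup_tP_t(\alpha,f)\le V$.
\end{proof}

The same argument gives information about individual states.

\begin{corollary}\label{C-Sinai}
Every ergodic coupling $\lambda$ with $\lambda|_A=\varphi$ satisfies $I(\lambda)\le h_\varphi(\alpha)$. If $\varphi$ is an extreme invariant
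state then $h_\varphi(\alpha)$ is the supremum of $S(\lambda'|_{D_1},\varphi\otimes Q)$ over all finite probability spaces $(K,Q)$ and all
couplings $\lambda'$ with marginals $\varphi$ and $Q^\Zb$.
\end{corollary}

\begin{proof}
For any invariant state $\varphi$, the supremum in the statement is nonnegative and is at most $h_\varphi(\alpha)$. By
Proposition~\ref{P-Bernoulli} and Lemma~\ref{L-easy}(2) it is at least $I(\lambda)$ for every ergodic $\lambda$ with $\lambda|_A=\varphi$.
When $\varphi$ is extreme, Lemma~\ref{L-comp} shows that it is therefore at least $h_\varphi(\alpha)$.
\end{proof}

\begin{remark}\label{R-compare}
If $\alpha$ is induced by a homeomorphism $T$ of a compact metrizable space then, by the classical variational principle \cite{Wal},
$P(\alpha,f)$ is the topological pressure of $f$ and $\hind(\alpha)=\htop(T)$. If $A$ is nuclear then the Voiculescu entropy of $\alpha$
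dominates each $h_\varphi(\alpha)$ \cite{Voi}, and hence is at least $\hind(\alpha)$. The two agree exactly when the Voiculescu entropy
obeys the variational principle. This is the case for the systems of \cite{NS1} and is not the case for the binary shifts of \cite{NST}.
\end{remark}

\section{Entropy and Banach space isomorphism}\label{S-linear}

A linear isomorphism need not take tests to tests, and it can change the norms in \eqref{E-main} by a constant factor. To avoid any loss
we will use both halves of Theorem~\ref{T-SM}, which together describe $s(\lambda)$ as a threshold. The point of the next two lemmas is that
this threshold can be detected by Rademacher averages in the dual space.

Let $r>0$ and $n\in\Nb$, and put $q=e^{-rn}$. Let $\zeta_w$ for $w\in K^n$ be independent random variables, each taking the values $1$ and
$-1$ with probability $q/2$ apiece and the value $0$ otherwise. For $\psi\in D^*$ we set
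\[ \Rad_n(\psi,r)=\frac1q\,\Eb\,\Big\|\sum_{w\in K^n}\zeta_w\psi_w\Big\| . \]
This is a seminorm in $\psi$.

\begin{lemma}\label{L-large}
Let $\lambda$ be an ergodic coupling and let $r>s(\lambda)$. Then $\liminf_n\Rad_n(\lambda,r)\ge1/2$.
\end{lemma}

\begin{proof}
Choose $r'$ with $s(\lambda)<r'<r$, and let $T\in D_n$ be a test with $\|\Tr T\|\le e^{r'n}$. Put $z=\sum_w\zeta_wT_w$ and
$\eta=e^{(r'-r)n/2}$. Since $(z+i)^{-1}$ is a contraction,
\[ \Rad_n(\lambda,r)\ge\frac1q\sum_w\operatorname{Re}\,\Eb\big(\zeta_w\lambda_w((z+i)^{-1})\big). \]
Fix $w$ and write $z=\zeta_wT_w+z'$. The element $z'$ is independent of $\zeta_w$ and satisfies $\Eb(z'^2)\le q\Tr T\le\eta^2$. We have
\[ (z+i)^{-1}-(\zeta_wT_w+i)^{-1}=-(z+i)^{-1}z'(\zeta_wT_w+i)^{-1}. \]
By the Cauchy--Schwarz inequality, conditionally on $\zeta_w$ the value of $\lambda_w$ on this difference has expected modulus at most
$\eta\|\lambda_w\|$. On the other hand, for $\zeta=\pm1$ we have
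\[ \operatorname{Re}\big(\zeta\lambda_w((\zeta T_w+i)^{-1})\big)=\lambda_w\big(T_w(1+T_w^2)^{-1}\big)\ge\tfrac12\lambda_w(T_w). \]
Since $\sum_w\|\lambda_w\|=1$, summing over $w$ gives $\Rad_n(\lambda,r)\ge\frac12\lambda(T)-\eta$. Thus
$\Rad_n(\lambda,r)\ge\frac12\theta_n(r'n)-\eta$, and Theorem~\ref{T-SM} completes the proof.
\end{proof}

\begin{lemma}\label{L-small}
Let $(A,\alpha)$ be a system and $\mu$ an ergodic measure on $K^\Zb$. Let $\psi$ be a $\gamma$-invariant linear functional on $D$ such that,
for some $R>0$,
\begin{equation}\label{E-dom}
|\psi(F)|\le R\int\|F(x)\|\,d\mu(x)\qquad(F\in D).
\end{equation}
If $0<r<h(\mu)-\hind(\alpha)$ then $\Rad_n(\psi,r)\to0$.
\end{lemma}

\begin{proof}
The real and imaginary parts of $\psi$ satisfy the same hypotheses, so we may assume that $\psi$ is self-adjoint and nonzero. By the
uniqueness of the Jordan decomposition, $|\psi|=\psi_++\psi_-$ is $\gamma$-invariant. For a clopen set $U\subseteq K^\Zb$ the projection $1_U$
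is central in $D$, and so $|\psi|(1_U)=\|\psi(1_U\,\cdot)\|\le R\mu(U)$. As $\mu$ is ergodic, it follows that $\omega=|\psi|/\|\psi\|$ is a
coupling whose marginal on $K^\Zb$ is $\mu$. Almost every component $\lambda$ of $\omega$ then has marginal $\mu$. By
Corollary~\ref{C-Sinai} and Theorem~\ref{T-VP}, these components satisfy
\begin{equation}\label{E-above}
s(\lambda)=h(\mu)-I(\lambda)\ge h(\mu)-\hind(\alpha)>r .
\end{equation}

Fix $n$. For each outcome of the variables $\zeta_w$ choose a self-adjoint contraction $z\in A$ with
$\sum_w\zeta_w\psi_w(z)\ge\frac12\|\sum_w\zeta_w\psi_w\|$. Put $y_w=q^{-1}\Eb(\zeta_wz)$. Since $\Eb|\zeta_w|=q$, the family $y=(y_w)$ is a
self-adjoint contraction in $D_n$, and by construction $\psi(y)\ge\frac12\Rad_n(\psi,r)$. Moreover
\[ 0\le\Eb\Big(\Big(z-\sum_w\zeta_wy_w\Big)^2\Big)=\Eb(z^2)-q\sum_wy_w^2 , \]
so that the test $T^{(n)}=y^2$ satisfies $\|\Tr T^{(n)}\|\le e^{rn}$. By \eqref{E-above} and Theorem~\ref{T-SM} we have
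$\lambda(T^{(n)})\to0$ for almost every component $\lambda$ of $\omega$, and so $\omega(T^{(n)})\to0$ by dominated convergence. Finally,
\[ \tfrac12\Rad_n(\psi,r)\le\psi(y)\le|\psi|(|y|)\le\|\psi\|\,\omega(T^{(n)})^{1/2}. \qedhere \]
\end{proof}

In the following theorem the map $\Phi$ is not assumed to be multiplicative, positive, or completely bounded.

\begin{theorem}\label{T-linear}
Let $(A,\alpha)$ and $(B,\beta)$ be systems. Suppose that there are a closed linear subspace $V\subseteq B$ with $\beta(V)=V$ and a bounded
linear surjection $\Phi:V\to A$ with $\Phi\circ\beta|_V=\alpha\circ\Phi$. Then $\hind(\alpha)\le\hind(\beta)$. In particular, if $\alpha$ and
$\beta$ are similar as Banach space operators then
\[ \sup_\varphi h_\varphi(\alpha)=\sup_{\varphi'}h_{\varphi'}(\beta), \]
the suprema being over the invariant states of the respective systems.
\end{theorem}

\begin{proof}
Suppose that $\hind(\alpha)>\hind(\beta)$. By Theorem~\ref{T-VP} and Lemma~\ref{L-comp} there is an ergodic coupling $\lambda$ for
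$(A,\alpha)$ with $I(\lambda)>\hind(\beta)$. Let $\mu$ be its marginal on $K^\Zb$, which is ergodic, and choose $r$ with
\[ s(\lambda)<r<h(\mu)-\hind(\beta). \]

We have $|\lambda(G)|\le\int\|G(x)\|\,d\mu(x)$ for every locally constant $G\in C(K^\Zb,A)$, and hence for every $G$. The functional
$F\mapsto\lambda(\Phi\circ F)$ on $C(K^\Zb,V)$ therefore satisfies \eqref{E-dom} with $R=\|\Phi\|$. It is invariant under the automorphism
$\gamma$ associated to $\beta$. Its extensions to $C(K^\Zb,B)$ which satisfy the same inequality form a weak$^*$ compact convex
$\gamma$-invariant set, which is nonempty by the Hahn--Banach theorem. By the Markov--Kakutani theorem this set contains a $\gamma$-invariant
functional $\psi$. Note that $\psi_w|_V=\lambda_w\circ\Phi$ for every word $w$.

By the open mapping theorem there is an $R'>0$ such that $\|\rho\|\le R'\|\rho\circ\Phi\|$ for all $\rho\in A^*$. Hence
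$\Rad_n(\lambda,r)\le R'\Rad_n(\psi,r)$ for all $n$. The right side tends to zero by Lemma~\ref{L-small} applied to $(B,\beta)$, and this
contradicts Lemma~\ref{L-large}. The last assertion follows by symmetry and Theorem~\ref{T-VP}.
\end{proof}

The hypothesis holds in particular when there is an equivariant isomorphic embedding of $A$ into $B$, or an equivariant bounded surjection from
$B$ onto $A$. In view of Remark~\ref{R-compare} we obtain:

\begin{corollary}\label{C-top}
Let $T$ and $S$ be homeomorphisms of compact metrizable spaces $X$ and $Y$. If there is an isomorphic embedding $C(X)\to C(Y)$ or a bounded linear
surjection $C(Y)\to C(X)$ which intertwines the composition operators, then $\htop(T)\le\htop(S)$. In particular, homeomorphisms with similar
composition operators have the same topological entropy.
\end{corollary}

The same conclusion holds with $(C(Y),S)$ replaced by any system on a nuclear $C^*$-algebra and $\htop(S)$ by its Voiculescu entropy.

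For the shift on $M_k^{\otimes\Zb}$, the trace has entropy $\log k$ \cite{CS} and the Voiculescu entropy is $\log k$ \cite{Voi}. Hence
$\hind=\log k$, which yields:

\begin{corollary}
If $k>l$ then $M_k^{\otimes\Zb}$ is not shift-equivariantly isomorphic, as a Banach space, to a quotient of a closed invariant subspace of
$M_l^{\otimes\Zb}$.
\end{corollary}

We close by noting that similarity is strictly weaker than conjugacy, even for homeomorphisms.

\begin{example}
Let $X=\{0,1,2\}^\Zb$ and $Z=\{0,1\}^\Zb$. Replacing each symbol $2$ by $0$ defines an equivariant retraction of $X$ onto $Z$, so that $C(X)$ is
equivariantly isomorphic to $C_0(X\setminus Z)\oplus C(Z)$. Let $Y$ be obtained by collapsing $Z$ to a point in $X$ and then attaching a new copy of
$Z$ to this point at one of its fixed points. Then $C(Y)$ is also equivariantly isomorphic to $C_0(X\setminus Z)\oplus C(Z)$. The composition
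operators on $C(X)$ and $C(Y)$ are thus similar, although the first system is topologically mixing and the second is not transitive. In accordance
with Corollary~\ref{C-top}, both have entropy $\log3$.
\end{example}

\begin{thebibliography}{99}

\bibitem{BB} I. Bjelakovi\'c and H. Boche. Ergodic classical-quantum channels: structure and coding theorems. {\it IEEE Trans. Inform. Theory} {\bf 54} (2008), 723--742.

\bibitem{BKSS} I. Bjelakovi\'c, T. Kr\"uger, R. Siegmund-Schultze, and A. Szko{\l}a. The Shannon--McMillan theorem for ergodic quantum lattice systems. {\it Invent. Math.} {\bf 155} (2004), 203--222.

\bibitem{BR} O. Bratteli and D. W. Robinson. {\it Operator Algebras and Quantum Statistical Mechanics 1}. Second edition. Springer, 1987.

\bibitem{Br} N. P. Brown. Topological entropy in exact $C^*$-algebras. {\it Math. Ann.} {\bf 314} (1999), 347--367.

\bibitem{CNT} A. Connes, H. Narnhofer, and W. Thirring. Dynamical entropy of $C^*$-algebras and von Neumann algebras. {\it Comm. Math. Phys.} {\bf 112} (1987), 691--719.

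\bibitem{CS} A. Connes and E. St{\o}rmer. Entropy for automorphisms of II$_1$ von Neumann algebras. {\it Acta Math.} {\bf 134} (1975), 289--306.

\bibitem{DW} I. Devetak and A. Winter. Classical data compression with quantum side information. {\it Phys. Rev. A} {\bf 68} (2003), 042301.

\bibitem{FGR} O. Fawzi, L. Gao, and M. Rahaman. Asymptotic equipartition theorems in von Neumann algebras. arXiv:2212.14700.

\bibitem{Fre} P. E. Frenkel. Integral formula for quantum relative entropy implies data processing inequality. {\it Quantum} {\bf 7} (2023), 1102.

\bibitem{GW} E. Glasner and B. Weiss. Quasi-factors of zero-entropy systems. {\it J. Amer. Math. Soc.} {\bf 8} (1995), 665--686.

\bibitem{HV} T. S. Han and S. Verd\'u. Approximation theory of output statistics. {\it IEEE Trans. Inform. Theory} {\bf 39} (1993), 752--772.

\bibitem{HP} F. Hiai and D. Petz. The proper formula for relative entropy and its asymptotics in quantum probability. {\it Comm. Math. Phys.} {\bf 143} (1991), 99--114.

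\bibitem{Hor} L. H\"ormander. {\it The Analysis of Linear Partial Differential Operators I}. Springer, 1983.

\bibitem{HY} W. Huang and X. Ye. A local variational relation and applications. {\it Israel J. Math.} {\bf 151} (2006), 237--279.

\bibitem{JN} B. Jacelon and R. Neagu. Brown--Voiculescu entropy revisited. arXiv:2506.18352.

\bibitem{DEBS} D. Kerr and H. Li. Dynamical entropy in Banach spaces. {\it Invent. Math.} {\bf 162} (2005), 649--686.

\bibitem{KL} D. Kerr and H. Li. Independence in topological and $C^*$-dynamics. {\it Math. Ann.} {\bf 338} (2007), 869--926.

\bibitem{KP} D. Kerr and C. Pinzari. Noncommutative pressure and the variational principle in Cuntz--Krieger-type $C^*$-algebras. {\it J. Funct. Anal.} {\bf 188} (2002), 156--215.

\bibitem{Kos} H. Kosaki. Relative entropy of states: a variational expression. {\it J. Operator Theory} {\bf 16} (1986), 335--348.

\bibitem{Mil} A. A. Milutin. Isomorphism of the spaces of continuous functions over compact sets of the cardinality of the continuum. {\it Teor. Funkci\u{\i} Funkcional. Anal. i Prilo\v{z}en.} {\bf 2} (1966), 150--156.

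\bibitem{Mor} H. Moriya. Variational principle and the dynamical entropy of space translation. {\it Rev. Math. Phys.} {\bf 11} (1999), 1315--1328.

\bibitem{NST} H. Narnhofer, E. St{\o}rmer, and W. Thirring. $C^*$-dynamical systems for which the tensor product formula for entropy fails. {\it Ergodic Theory Dynam. Systems} {\bf 15} (1995), 961--968.

\bibitem{NS1} S. Neshveyev and E. St{\o}rmer. The variational principle for a class of asymptotically Abelian $C^*$-algebras. {\it Comm. Math. Phys.} {\bf 215} (2000), 177--196.

\bibitem{NS2} S. Neshveyev and E. St{\o}rmer. The McMillan theorem for a class of asymptotically Abelian $C^*$-algebras. {\it Ergodic Theory Dynam. Systems} {\bf 22} (2002), 889--897.

\bibitem{NS3} S. Neshveyev and E. St{\o}rmer. {\it Dynamical Entropy in Operator Algebras}. Springer, 2006.

\bibitem{OP} M. Ohya and D. Petz. {\it Quantum Entropy and Its Use}. Springer, 1993.

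\bibitem{PWY} C. Pinzari, Y. Watatani, and K. Yonetani. KMS states, entropy and the variational principle in full $C^*$-dynamical systems. {\it Comm. Math. Phys.} {\bf 213} (2000), 331--379.

\bibitem{ST} J.-L. Sauvageot and J.-P. Thouvenot. Une nouvelle d\'efinition de l'entropie dynamique des syst\`emes non commutatifs. {\it Comm. Math. Phys.} {\bf 145} (1992), 411--423.

\bibitem{Voi} D. Voiculescu. Dynamical approximation entropies and topological entropy in operator algebras. {\it Comm. Math. Phys.} {\bf 170} (1995), 249--281.

\bibitem{Wal} P. Walters. {\it An Introduction to Ergodic Theory}. Springer, 1982.

\end{thebibliography}

\end{document}
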